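# Global solutions of the energy-critical damped wave equation are bounded and resolve into stationary bubbles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing energy-critical damped wave equation in dimensions 3, 4 and 5. Inui proved that a global solution with finite Strichartz norm tends to zero. We describe all global solutions, with no symmetry assumption and no a priori bound. Every global solution is bounded in $\dot H^1\times L^2$, its kinetic energy tends to zero, and at all large times it is close to a sum of decoupled stationary solutions.

## 1. Introduction

Throughout, $d\in\{3,4,5\}$, $p=\frac{d+2}{d-2}$, $2^*=p+1$, $\kappa=\frac{d-2}2$ and $f(u)=|u|^{p-1}u$. We consider complex-valued solutions, in the sense of [I, Definition 1.1], of
$$u_{tt}-\Delta u+u_t=f(u),\qquad \vec u(0)\in H^1(\mathbb R^d)\times L^2(\mathbb R^d),\tag{1}$$
where $\vec u=(u,u_t)$. Put $\mathcal H=\dot H^1\times L^2$ and
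$$J(u)=\tfrac12\|\nabla u\|_2^2-\tfrac1{2^*}\|u\|_{2^*}^{2^*},\qquad E(\vec u)=J(u)+\tfrac12\|u_t\|_2^2 .$$
Then $\frac d{dt}E=-\|u_t\|_2^2$. A *bubble* is a nonzero $Q\in\dot H^1$ with $-\Delta Q=f(Q)$. The sharp Sobolev inequality gives
$$\|\nabla Q\|_2^2=\|Q\|_{2^*}^{2^*}=dJ(Q)\ge dJ(W),\qquad W=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\kappa}.$$

### Known results

* Inui [I] proved local well-posedness and small-data global existence for (1). He showed that global solutions in $L^{2(d+1)/(d-2)}_{t,x}$ tend to zero in $H^1\times L^2$ (Theorem 1.4). He also showed that data with $E<J(W)$ and $\|\nabla u_0\|_2^2<\|u_0\|_{2^*}^{2^*}$ blow up (Theorem 1.5). Inui and Wakasugi [IW] extended the Cauchy theory to $d\ge6$.
* The strongest large-data result for (1) that I know is the soliton resolution theorem of Gu and Zhao [GZ]. It concerns real **radial** solutions in dimensions $d\geq 6$ that are **assumed bounded** in $H^1\times L^2$. It leaves the lower dimensions open.
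* For the undamped equation, Duyckaerts, Jia, Kenig and Merle [DJKM] proved resolution of bounded nonradial solutions along one sequence of times. Chen, Holmer and Shen [CHS1] recently obtained resolution along a subsequence of every sequence, for bounded global solutions in $d=3$.
* For the energy-critical heat equation, see Aryan [A] and the work of Ishiwata discussed there.

### New results

**Theorem 1.** Let $u$ be any solution of (1) on $[0,\infty)$. Then $E_\infty=\lim_{t\to\infty}E(\vec u(t))$ is nonnegative, and as $t\to\infty$,
$$\|u_t(t)\|_2\to0,\qquad \|\nabla u(t)\|_2^2\to dE_\infty,\qquad \|u(t)\|_{2^*}^{2^*}\to dE_\infty .$$
Moreover, every sequence $t_n\to\infty$ has a subsequence along which
$$u(t_n)=\sum_{j=1}^N\lambda_{j,n}^{-\kappa}\,Q_j\Big(\frac{\cdot-x_{j,n}}{\lambda_{j,n}}\Big)+o_{\dot H^1}(1).\tag{2}$$
Here $N\ge0$, the $Q_j$ are bubbles, $\sum_jJ(Q_j)=E_\infty$, and for $i\ne j$,
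$$\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\lambda_{i,n}}\to\infty .$$

In particular, the $\dot H^1$ distance from $u(t)$ to the set of sums of at most $E_\infty/J(W)$ bubbles tends to zero in continuous time. Inui's decay theorem becomes the case $N=0$.

**Corollary 2.** For a global solution of (1), the following are equivalent:

* (a) $E(\vec u(t))<J(W)$ for some $t$;
* (b) $\liminf_{t\to\infty}\|\nabla u(t)\|_2<\|\nabla W\|_2$;
* (c) $u\in L^{2(d+1)/(d-2)}([0,\infty)\times\mathbb R^d)$;
* (d) $\vec u(t)\to0$ in $H^1\times L^2$.

**Corollary 3.** Let $u$ be a real radial global solution of (1). There are $N\ge0$, signs $\iota_j$, and scales $\lambda_j(t)$ with $\lambda_j/\lambda_{j+1}\to0$, such that
$$\vec u(t)=\sum_{j=1}^N\big(\iota_j\lambda_j(t)^{-\kappa}W(\cdot/\lambda_j(t)),0\big)+o_{\mathcal H}(1).$$

Dissipation gives only $\int_0^\infty\|u_t\|_2^2\,dt<\infty$. By itself this does not exclude brief, violent collisions of concentrated bubbles. The next theorem excludes them. It concerns the forced equation
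$$\Box u:=u_{tt}-\Delta u=f(u)+F.\tag{3}$$
A solution of (3) on a compact time interval has $\vec u\in C_t\mathcal H$, $u\in L^p_tL^{2p}_x$ and $F\in L^2_{t,x}$.

**Theorem 4.** Let $u_n$ solve (3) on $[-1,1]$ with forces $F_n$. Suppose that $\vec u_n(0)$ is bounded in $\mathcal H$ and that $\|\partial_tu_n\|_{L^2_{t,x}}+\|F_n\|_{L^2_{t,x}}\to0$. Then
$$\|\partial_tu_n(0)\|_2+\|\Delta u_n(0)+f(u_n(0))\|_{H^{-1}}\to0 .$$

Rescaling about an arbitrary time turns this into a Liouville theorem. A solution of $\Box u=f(u)$ on $\mathbb R^{1+d}$ with $\liminf_{T\to\infty}T^{-1}\int_{-T}^T\|u_t\|_2^2\,dt=0$ is stationary.

**Scope.** Unlike [GZ], this paper does not treat $d\ge6$ or finite-time blow-up. In the nonradial case the $Q_j$ may depend on the subsequence. For the undamped equation such dependence does occur [CHS2].

**Method and credit.** We use the self-similar energy of [MZ, KM, DJKM], exterior energy as in [DKM], and a localized virial identity as in [JL]. A two-sided argument in time appears for $d=3$ in [CHS1]. The intermediate value argument in Section 7 follows an idea I recall from Ishiwata's work on the heat equation.

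The main step is Proposition 9. There we replace the tail of the data by a harmonic function, and use a small force to shield the uncontrolled core of the solution from this change. Monotonicity of the self-similar energy then shows that the replacement cannot have lowered the energy by much.

## 2. Preliminaries

We identify $\mathbb C$ with $\mathbb R^2$, so products in integral identities are real inner products. Write $\partial=(\partial_t,\nabla)$ and $\Lambda=x\cdot\nabla+\kappa$, and let $\nabla^{\rm ang}$ be the angular part of $\nabla$. Fix a smooth nondecreasing $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and write $\vartheta(x)=\vartheta(|x|)$. Put $X=L^p_tL^{2p}_x$ and $\|v\|_{X(\Omega)}=\|1_\Omega v\|_X$.

The Strichartz estimates [GV] state that for $2<a\le\infty$ and $\frac1a+\frac db=\kappa$,
$$\|v\|_{L^aL^b}+\|\vec v\|_{L^\infty\mathcal H}\lesssim\|\vec v(0)\|_{\mathcal H}+\|\Box v\|_{L^1L^2}.\tag{4}$$
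This includes $X$. We use two standard facts.

* *Small data.* If $s=\|\vec u(0)\|_{\mathcal H}+\|F\|_{L^1L^2}$ is small, then (3) has a solution of size $O(s)$ in $X$ and $L^\infty\mathcal H$. It differs from the free wave by $O(s^p+\|F\|_{L^1L^2})$ in $L^\infty\mathcal H$.
* *Finite speed.* Two solutions with the same data on a ball, and the same force on the light cone over it, agree in that cone.

All multiplier identities below follow by mollification, since $f(u)\in L^1L^2$.

Let $q=\frac{2(d-1)}{d-2}$. Integration along rays, and the Gagliardo–Nirenberg inequality on the sphere, give
$$\int_{|x|=r}|w|^q\le q\,\|w\|^{q-1}_{L^{2^*}(|x|>r)}\|\nabla w\|_{L^2(|x|>r)},\tag{5}$$
$$\int_{|x|=r}|w|^{2^*}\lesssim\|w\|_{L^q(|x|=r)}^{p-1}\int_{|x|=r}\Big(|\nabla^{\rm ang}w|^2+\frac{|w|^2}{r^2}\Big).\tag{6}$$

For a solution of (3) on $|t|\le L$ with data $(u_0,u_1)$, define
$$e[u]=\tfrac12|\partial u|^2-\tfrac1{2^*}|u|^{2^*},\qquad \nu[u]=|\partial u|^2+|x|^{-2}|u|^2+|u|^{2^*}.$$
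For $0<R\le L$, set
$$m(R)=\int\min\Big(1,\frac{|x|^2}{R^2}\Big)\nu[u](0)\,dx,\qquad G(R)=\frac1R\int_{-R}^R\|u_t\|_2^2\,dt,$$
$$\delta(R)=m(R)+G(R)+R\|F\|_{L^2_{t,x}}^2 .$$
A bar denotes the spherical mean. Let $b(R)=R|\bar u_0(R)|^2$ if $d=3$, and $b=0$ otherwise.

These quantities are compatible with the scaling $u\mapsto\lambda^\kappa u(\lambda t,\lambda x)$. The function $m$ is nonincreasing, $m$ and $\delta$ are continuous, and
$$\delta(R)\le(L/R)^2\delta(L).\tag{7}$$

**Lemma 5.** Let $T\le L$.

(a) $\displaystyle\int_{|t|\le T/2}\int_{|x|\le T}|x|^2\nu[u]\lesssim T^3\delta(T)$.

(b) If $0<\beta<1$ and $\delta(T)$ is small depending on $\beta$, then
$$\|u\|^2_{X(|t|\le T/4,\ |x|\ge\beta T)}+\sup_{|t|\le T/4}\int_{|x|\ge\beta T}\nu[u](t)\le C_\beta\,\delta(T).$$

*Proof.* Take $T=1$ and write $\delta=\delta(1)$. Since $\|u(t)-u_0\|_2^2\le G(1)$, we have $\int\langle x\rangle^{-2}|u(t)|^2\lesssim\delta$ for $|t|\le1$.

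Let $\omega=|x|^2(1+|x|^2)^{-2}$. Then $|\nabla\omega|^2\lesssim\omega$ and $\omega+|\Delta\omega|\lesssim\langle x\rangle^{-2}$. Let $\psi\in C_c^\infty(-1,1)$ be even, nonincreasing in $|t|$, and equal to $1$ on $[-\frac12,\frac12]$. Put
$$I=\iint\psi\omega|\nabla u|^2,\qquad P=\iint\psi\omega|u|^{2^*}.$$
Testing (3) with $\psi\omega u$ gives $|I-P|\lesssim\delta$. We also have
$$\int\omega e[u](t)=\int\omega e[u](0)+\int_0^t\!\!\int u_t\,(\omega F-\nabla\omega\cdot\nabla u).$$
Multiply by $\psi(t)$, use $\psi(t)\le\psi(s)^{1/2}$ for $|s|\le|t|$, and integrate in $t$. This gives $\frac12I-\frac1{2^*}P\le C\delta+C\sqrt{\delta I}$. Hence $I+P\lesssim\delta$, which proves (a).

For (b), the small solution with data $\vartheta(8x)\vec u(0)$ agrees with $u$ on $|x|>\frac14+|t|$. Together with (a), this gives
$$\int_{|t|\le1/2}\int_{|x|\ge\beta/4}\nu[u]\le C_\beta\delta .$$
So every time in $[-\frac14,\frac14]$ is within $\beta/4$ of one of $O(1/\beta)$ times $t'$ with $\int_{|x|\ge\beta/4}\nu[u](t')\le C_\beta\delta$. The small solution with data $\vartheta(4x/\beta)\vec u(t')$ at time $t'$ agrees with $u$ on $|x|>\beta/2+|t-t'|$. This proves (b). ∎

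For $a>0$ put $\tau=t+a$, $\rho=(\tau^2-|x|^2)^{1/2}$ and $S_aw=\tau w_t+\Lambda w$. The self-similar energy is $\mathcal E_a(t)=\int\mathfrak e_a[w]\,dx$, where
$$\mathfrak e_a[w]=\frac\tau\rho\Big(\frac{|S_aw|^2}{2\tau^2}+\frac{|\nabla w|^2}2-\frac{|x\cdot\nabla w|^2}{2\tau^2}+\frac{\kappa(\kappa+1)|w|^2}{2\tau^2}-\frac{|w|^{2^*}}{2^*}\Big).$$
On $|x|\le\tau/2$, expanding gives
$$\mathfrak e_a[w]=e[w]+\rho^{-1}w_t\Lambda w+O(\tau^{-2}|x|^2\nu[w]).\tag{8}$$

**Lemma 6.** Let $w$ solve $\Box w=f(w)+H$ on $[0,t_1]$, with support in $|x|\le t+a/2$. Then
$$\mathcal E_a(t_1)+\frac12\int_0^{t_1}\!\!\int\frac{|S_aw|^2}{\rho^3}\le\mathcal E_a(0)+\frac12\int_0^{t_1}\!\!\int\rho|H|^2 .$$

*Proof.* Put $s=\log\tau$, $y=x/\tau$, $U=\tau^\kappa w$ and $\varpi=(1-|y|^2)^{-1/2}$. The equation becomes
$$U_{ss}-2y\cdot\nabla U_s-(d-1)U_s-\varpi^{-1}\operatorname{div}\big(\varpi(\nabla U-y\,(y\cdot\nabla U))\big)+\kappa(\kappa+1)U=f(U)+\tau^{\kappa+2}H .$$
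Multiply by $\varpi U_s$ and use $\operatorname{div}(y\varpi)-(d-1)\varpi=\varpi^3$. In the original variables the result is
$$\mathcal E_a'=-\int\rho^{-3}|S_aw|^2+\int\rho^{-1}H\,S_aw .$$
Now apply the Cauchy–Schwarz inequality. ∎

## 3. Two linear lemmas

For $k\ge0$ let
$$\Omega_k=\{t\ge0,\ 2^k\le1+t+|x|<2^{k+1}\},\qquad\Gamma=\{t\ge0,\ |x|\le(1+t)/4\}.$$
Define $\|v\|_Y^2=\sum_k\|v\|_{Y_k}^2$, where
$$\|v\|_{Y_k}=\|v\|_{X(\Omega_k)}+\sup_{(t,r)}\|v(t)\|_{L^q(|x|=r)}+2^{-k/2}\big\||\partial v|+2^{-k}|v|\big\|_{L^2(\Omega_k\cap\Gamma)} .$$
The supremum is over the spheres $\{t\}\times\{|x|=r\}$ contained in $\Omega_k$.

**Lemma 7.** $\ \|v\|_Y^2\lesssim\|\vec v(0)\|_{\mathcal H}^2+\sum_k\|\Box v\|^2_{L^1L^2(\Omega_k)}$.

*Proof.* Split the data by a dyadic partition of unity on $1+|x|\sim2^j$, and split $\Box v=\sum_j1_{\Omega_j}\Box v$. Let $v_j$ be the corresponding solutions, and let $c_j$ be the right side of (4) for $v_j$. By Hardy's inequality, $\sum c_j^2$ is bounded by the right side of the lemma.

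By finite speed, $v_j=0$ on $\Omega_k$ for $k<j-2$. By (4), (5) and Hardy's inequality, $\|v_j\|_{Y_k}\lesssim c_j$ for all $k$. By Young's inequality it therefore suffices to prove
$$\|v_j\|_{Y_k}\lesssim2^{-c(k-j)}c_j\qquad(k>j+5)$$
for some $c>0$.

After rescaling by $2^j$ and dividing by $c_j$, we have a wave $v$ of energy $O(1)$, free for $t\ge2$ and supported in $|x|\le t+4$. We need power decay as $t\to\infty$.

Let $Z$ be the identity, a rotation field, a boost, or $t\partial_t+x\cdot\nabla$. Then $Zv$ is a free wave with data bounded in $L^2\times\dot H^{-1}$ at $t=2$, so $\|Zv(t)\|_2\lesssim1$. The standard pointwise bound
$$|t-|x||\,|\partial v|+t|\nabla^{\rm ang}v|\lesssim\sum_Z|Zv|$$
and Hardy's inequality give
$$\|\partial v(t)\|_{L^2(|x|\le3t/4)}+\|\nabla^{\rm ang}v(t)\|_2+\||x|^{-1}v(t)\|_2\lesssim t^{-1}.$$
This handles the third term of $Y_k$. By (5) and (6) it also gives $\|v(t)\|_{2^*}^{2^*}\lesssim t^{-2}$. The second term then decays by (5). The first decays by interpolation between $L^\infty L^{2^*}$ and a pair in (4) with $2<a<p$. ∎

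Given $0<\eta<1$, let $\chi_0(y)=1$ for $|y|\ge\frac18$, and
$$\chi_0(y)=1-\vartheta\Big(1+\eta\log\frac{\log|y|}{\log(1/8)}\Big)\qquad\text{for }|y|<\tfrac18 .$$
Then $\chi_0$ is smooth and vanishes on a ball $|y|\le\beta=\beta(\eta)$. On $|y|\le\frac18$,
$$|y||\nabla\chi_0|+|y|^2|\nabla^2\chi_0|\lesssim\eta/|\log|y||.\tag{9}$$
Set $\chi(t,x)=\chi_0(x/(1+t))$. Directly from the definition of $Y$,
$$\mathcal C(v):=\int_0^\infty\!\!\int(1+t)\,|[\Box,\chi]v|^2\le C_\eta\|v\|_Y^2.\tag{10}$$
For a free wave $z$ of finite energy, let
$$\operatorname{Ext}(z)=\sum_\pm\lim_{t\to\pm\infty}\int_{|x|>|t|+1/16}|\partial z|^2 .$$
Each of these integrals is nonincreasing in $|t|$.

**Lemma 8.** Let $A\ge100$, let $z$ be a free wave of finite energy, and let $\phi\in H^2$ be supported in $1\le|x|\le A$. If $d=3$, assume that $z$ and $\phi$ have zero spherical means. Then the free wave $v$ with data $\vartheta\vec z(0)-(\phi,0)$ satisfies
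$$\mathcal C(v)\le C_A\eta^2\big(\|\vec z(0)\|_{\mathcal H}^2+\|\phi\|_{H^2}^2\big)+C_\eta\operatorname{Ext}(z).$$

*Proof.* We use the incoming radiation field $g\in L^2(\mathbb R\times S^{d-1})$ of $z$; see [LSW, §§1–2]. The map $\vec z(0)\mapsto\sqrt2g$ is a bijective isometry, and
$$\lim_{t\to-\infty}\int_{|x|>|t|+R}|\partial z|^2=2\|g\|^2_{L^2(s>R)},\qquad z(t,x)=c_d\int_{S^{d-1}}(\partial_s^{\frac{d-3}2}g)(t+x\cdot\omega,\omega)\,d\omega .$$
Here $\partial_s^{1/2}g=\partial_s\big((\pi s)_+^{-1/2}*g\big)$. The last formula holds for test functions $g$ and extends by density.

Write $z=z_1+z_2$ by restricting $g$ to $s>\frac1{16}$ and to $s\le\frac1{16}$. Then $\|\vec z_1(0)\|^2_{\mathcal H}\le\operatorname{Ext}(z)$. By (10) and Lemma 7, $z_1$ contributes at most $C_\eta\operatorname{Ext}(z)$.

Let $w$ be the free wave with data $\vartheta\vec z_2(0)-(\phi,0)$. We claim that
$$\iint_\Gamma\sum_{j=0}^2(1+t)^{2j-3}|\partial^jw|^2\le C_A\big(\|\vec z(0)\|_{\mathcal H}^2+\|\phi\|_{H^2}^2\big).\tag{11}$$
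The data of $w$ vanish in the unit ball, so $w=0$ on $\Gamma\cap\{t\le\frac12\}$. On the rest of $\Gamma$ we have $t-|x|-\frac1{16}\ge t/8$. Write $w=z_2-w'-w''$, where $w'$ has data $(1-\vartheta)\vec z_2(0)$ and $w''$ has data $(\phi,0)$.

*The term $z_2$.* In $O=\{t>|x|+\frac1{16}\}$, the wave $z_2$ vanishes if $d$ is odd. If $d=4$, it is smooth in $O$ and equals
$$c\int_{S^3}\int_{s\le1/16}(t+x\cdot\omega-s)^{-3/2}g(s,\omega)\,ds\,d\omega .$$
Hence $|\partial^jz_2|\lesssim t^{-j}h(t)$ on $\Gamma\cap\{t\ge\frac12\}$, where $h(t)=\int(t+|s|)^{-3/2}\|g(s)\|_{L^2(S^3)}\,ds$. Schur's test gives $\int_0^\infty t\,h^2\,dt\lesssim\|g\|_2^2$, which is the required bound.

*The terms $w',w''$ for $t\ge4A$.* Their data are supported in $|x|\le A$. On this part of $\Gamma$ they vanish if $d$ is odd. If $d=4$, the fundamental solution bounds their derivatives of order $j$ by $C_At^{-3-j}$ times the norm of the data. This suffices.

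*The terms $w',w''$ for $\frac12\le t\le4A$.* For $w''$ use the $H^2$ energy estimate. For $w'$ use propagation of singularities [H, §23.1]. The $H^2$ wave front set of a free wave with data $(v_0,v_1)$ is the union of the null bicharacteristics issued from the $H^2$ wave front sets of $v_0\pm i|\nabla|^{-1}v_1$, low frequencies being irrelevant.

Multiplying both data by $\theta=1-\vartheta\in C_c^\infty$ multiplies these two functions by $\theta$ modulo $H^2$, because $[|\nabla|^{-1},\theta]$ has order $-2$. Thus $WF_{H^2}(w')\subset WF_{H^2}(z_2)$, and so $w'\in H^2_{\rm loc}(O)$. The closed graph theorem, applied to $g1_{s\le1/16}\mapsto w'$, gives the bound on compact subsets of $O$. This proves (11).

Finally, for $U\in H^2(B_{1/4})$, with $U(0)=0$ if $d=3$,
$$\Big\|\frac{U}{|y|^2\log|y|}\Big\|_{L^2(B_{1/8})}\lesssim\Big\|\frac{\nabla U}{|y|}\Big\|_{L^2(B_{1/4})}+\|U\|_{L^2(B_{1/4})}\lesssim\|U\|_{H^2(B_{1/4})}.$$
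The first step is the weighted Hardy inequality on each ray; the logarithm is needed only for $d=4$. If $d=3$, then $w$ has zero spherical means, so $w(t,0)=0$ for almost every $t\geq 0$.

Apply this inequality to $w(t,(1+t)y)$, and the ordinary Hardy inequality to $\partial w$. By (9), $\mathcal C(w)$ is at most $C\eta^2$ times the left side of (11). ∎

## 4. The comparison argument

**Proposition 9.** There are $A\ge100$, $\varepsilon_1>0$ and $C_1$ with the following property. Let $u_n$ solve (3) on $|t|\le L_n$, and suppose that
$$L_n\to\infty,\qquad\delta_n(L_n)\to0,\qquad\sup_{1\le R\le L_n}\delta_n(R)\le\varepsilon_1 .$$
Then
$$\delta_n(1)\le C_1m_n(1)+o(1),\tag{12}$$
$$m_n(A)\le\tfrac1{4A}m_n(1)+C_1b_n(1)+o(1),\tag{13}$$
$$b_n(A)^{1/2}\le A^{-1/2}b_n(1)^{1/2}+C_1m_n(1)^{p/2}+o(1).\tag{14}$$

*Proof.* We choose $A$ first, then $\eta$, then $\varepsilon_1$. Drop the index $n$, and write $m=m(1)$ and $\gamma=\frac2{d-2}$. Note that $m^p\le m^{2^*/2}\le\varepsilon_1^\gamma m$. For $d=3$ let
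$$\bar m=\int_{|x|\ge1}\big(|\bar u_1|^2+|\nabla\bar u_0|^2+|x|^{-2}|\bar u_0|^2\big)\le m,$$
and let $\bar m=0$ otherwise. Denote by $\mathrm{Err}$ any quantity of the form
$$CA^{-2}(\log A)\,m+C_A\eta^2m+C_{A,\eta}(\bar m+\varepsilon_1^\gamma m)+o(1).$$

**Step 1: the exterior energy is small.** Let $z$ be the free wave with data $\vartheta(32x)\vec u(0)$. Its energy is $O(m)$. The small solution of (3) with these data agrees with $u$ on $|x|>|t|+\frac1{16}$, and differs from $z$ by $O(m^{p/2})+o(1)$ in $L^\infty\mathcal H$. By Lemma 5(b), $\int_{|x|\ge L/4}\nu[u](\pm L/4)\to0$. Hence
$$\operatorname{Ext}(z)\lesssim m^p+o(1).\tag{15}$$

If $d=3$, then $r\bar z$ solves the one-dimensional wave equation, and $\||x|^{-1}z(t)\|_2\to0$ as $|t|\to\infty$. Transporting $(\partial_t\pm\partial_r)(r\bar z)$ along characteristics gives
$$\int_1^\infty\big(|(r\bar u_0)'|^2+|r\bar u_1|^2\big)dr\lesssim\operatorname{Ext}(z).$$
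Integrating $(r\bar u_0)'$ over $[1,A]$ now proves (14). We also have $\int_1^\infty r^2|\bar u_0'|^2=\int_1^\infty|(r\bar u_0)'|^2+b(1)$. With Hardy's inequality this yields
$$b(1)\lesssim\bar m\lesssim b(1)+m^p+o(1).\tag{16}$$

**Step 2: the comparison data.** Let $H_R$ equal $u_0$ in $B_R$ and equal the finite-energy harmonic extension of $u_0|_{|x|=R}$ outside $B_R$. Then
$$\int_1^2\vartheta'(R)H_R\,dR=(1-\vartheta)u_0+\Phi,\qquad\Phi:=\int_1^2\vartheta'(R)1_{|x|>R}H_R\,dR .$$
By convexity and Dirichlet's principle,
$$\|\nabla((1-\vartheta)u_0+\Phi)\|_2^2\le\|\nabla H_2\|_2^2=\|\nabla u_0\|_2^2-\|\nabla(u_0-H_2)\|_2^2.\tag{17}$$

The averaging gains a derivative. On spherical harmonics of degree $j$,
$$(r\partial_r+j+d-2)\Phi_j=r\vartheta'u_{0,j},\qquad\text{so}\qquad r^2\Delta\Phi_j=(r\partial_r-j)(r\vartheta'u_{0,j}).$$
Thus $\Phi=0$ in $B_1$, $\Delta\Phi$ is supported in $1\le|x|\le2$, and $\|\nabla\Phi\|_2^2+\|\Delta\Phi\|_2^2\lesssim m$.

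Both $h=\Phi$ and $h=H_2$ are harmonic outside $B_2$. A finite-energy harmonic function decays like $|x|^{2-d}$, and like $|x|^{1-d}$ if its spherical means vanish. Hence
$$|h|+|x||\nabla h|\lesssim m^{1/2}|x|^{-d/2}+\bar m^{1/2}|x|^{-1}\qquad(|x|\ge3).\tag{18}$$

Define
$$\phi=(1-\vartheta(8x/A))\Phi,\qquad\vec w(0)=(1-\vartheta)\vec u(0)+(\phi,0),$$
$$D=\|\nabla(u_0-H_2)\|_2^2+\|u_1\|^2_{L^2(|x|\ge2)}.$$
The pair $\vec w(0)$ is supported in $|x|\le A/4$ and equals $\vec u(0)$ in $B_1$. Also $\|\phi\|_{H^2}^2\le C_Am$. By Sobolev's inequality, all potential energy terms in $|x|\ge1$ are $O(m^{2^*/2})$. So (17) and (18) give
$$E(\vec w(0))\le E(\vec u(0))-\tfrac12D+\mathrm{Err},\qquad A^{-2}\int|x|^2\nu[w](0)\le\mathrm{Err}.\tag{19}$$
Writing $u_0=(u_0-H_2)+H_2$ on $|x|\ge3$, and using Hardy's inequality and (18), we also get
$$m(A)\le CD+\mathrm{Err}.\tag{20}$$

**Step 3: the comparison solution.** Let $k_*$ be the largest integer with $2^{k_*+3}\le L$, and let $\Omega=\bigcup_{k\le k_*}\Omega_k$. This is a backward light cone. We solve
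$$\Box v=1_\Omega\big(\mathcal N(v)+F\big),\qquad\vec v(0)=\vec u(0)-\vec w(0)=\vartheta\vec z(0)-(\phi,0),$$
where
$$\mathcal N(v)=1_{\chi>0}\,\frac{f(u)-f(u-\chi v)}\chi .$$
We have $\mathcal N(0)=0$ and
$$|\mathcal N(v)-\mathcal N(v')|\lesssim1_{\chi>0}(|u|+|v|+|v'|)^{p-1}|v-v'|.$$

On $\Omega_k\cap\{\chi>0\}$ we have $|x|\ge\beta2^{k-1}$. Lemma 5(b) with $T=2^{k+3}$ therefore gives
$$\|u\|^2_{X(\Omega_k\cap\{\chi>0\})}\le C_\eta\varepsilon_1\qquad(k\le k_*).$$
Also $\|\vec v(0)\|_{\mathcal H}^2\lesssim m$ and $\sum_{k\le k_*}\|F\|^2_{L^1L^2(\Omega_k)}\le L\|F\|_{L^2}^2\to0$.

For small $\varepsilon_1$, Lemma 7 and the contraction principle in $\ell^2_kX(\Omega_k)$ produce $v$. If $v_{\rm lin}$ is the free wave with the same data, then
$$\|v\|_Y^2\lesssim m+o(1),\qquad\|v-v_{\rm lin}\|_Y^2\lesssim\sum_k\|\Box v\|^2_{L^1L^2(\Omega_k)}\le C_\eta\varepsilon_1^\gamma m+o(1).\tag{21}$$

Set $w=u-\chi v$ in $\Omega$. It has the data chosen in Step 2, and
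$$\Box w=f(w)+H,\qquad H=(1-\chi)F-[\Box,\chi]v .$$
The force $H$ is supported in $|x|\le(1+t)/8$. By finite speed, $w$ is supported in $|x|\le t+A/4$.

Apply Lemma 8 and (15) to $v_{\rm lin}$. If $d=3$, first remove its radial part, which has energy $O(\bar m)$ and is covered by (10) and Lemma 7. Apply (10) and (21) to $v-v_{\rm lin}$. For $a\in\{A,2A\}$ we have $\rho\le2A(1+t)$, so
$$\iint_\Omega\rho|H|^2\le\mathrm{Err}.\tag{22}$$

**Step 4: the self-similar energy at a late time.** We claim that for $a\in\{A,2A\}$ there is $t_1\ge1$ such that $\{0\le t\le t_1,\ |x|\le t+A/4\}\subset\Omega$ and
$$\mathcal E_a(t_1)\ge E(\vec u(0))-o(1).\tag{23}$$

By (7), there are integers $N_n\to\infty$, with $k_*-N_n\to\infty$, such that $\delta(2^{k+3})\to0$ uniformly for $k_*-N_n\le k\le k_*-2$. Since $\|v\|_Y$ is bounded, we can choose such a $k$ with
$$\|v\|_{Y_k}+\|v\|_{Y_{k+1}}+\|v\|_{Y_{k+2}}\to0 .$$
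Let $T=2^k$ and $t\in[T,2T]$. At these times the support of $w$ lies in $\Omega_k\cup\Omega_{k+1}\cup\Omega_{k+2}$. We use Lemma 5 at scale $8T$.

Outside $\Gamma$ we have $\tau\lesssim|x|$. There $\|w(t)\|_{L^q(|x|=r)}\to0$ uniformly, by Lemma 5(b), (5) and the choice of $k$. Since $|\nabla w|^2-\tau^{-2}|x\cdot\nabla w|^2\ge|\nabla^{\rm ang}w|^2$, inequality (6) shows that $\mathfrak e_a[w]$ has nonnegative integral over each sphere outside $\Gamma$.

Inside $\Gamma$, the functions $w$ and $u$ differ only where $|x|\ge\beta(1+t)$. The integrals of $\nu[u]$ and $\nu[v]$ over that region tend to zero on average over $[T,2T]$. For $u$ this is Lemma 5(b); for $v$ it follows from the choice of $k$ and (6). So we may replace $\mathfrak e_a[w]$ by $\mathfrak e_a[u]$ in $\Gamma$. By (8),
$$\mathfrak e_a[u]=e[u]+O\big(|u_t|^2+T^{-2}|x|^2\nu[u]\big)\qquad\text{in }\Gamma .$$
The error has average integral $O(\delta(8T))$ by Lemma 5(a).

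Finally, the integral of $e[u]$ outside $\Gamma$ tends to zero by Lemma 5(b), and $|E(\vec u(t))-E(\vec u(0))|\le\iint|F||u_t|\le\delta(L)$. So (23) holds on average over $[T,2T]$, and hence at some $t_1$.

**Step 5: conclusion.** Lemma 6, (22) and (23) give
$$E(\vec u(0))+\frac12\int_0^1\!\!\int\frac{|S_aw|^2}{\rho^3}\le\mathcal E_a(0)+\mathrm{Err}.$$
Repeat the construction for $u(-t)$, and call the two comparison solutions $w^\pm$. Their data differ only in the sign of the velocity. When we add the two inequalities, the term $\rho^{-1}w_t\Lambda w$ in (8) therefore cancels. By (19),
$$D+\frac12\sum_\pm\int_0^1\!\!\int\frac{|S_aw^\pm|^2}{\rho^3}\le\mathrm{Err}\qquad(a=A,2A).\tag{24}$$
With (20) this gives $m(A)\le\mathrm{Err}$. Insert (16), and choose $A$ large, then $\eta$ small, then $\varepsilon_1$ small. This proves (13).

With these constants fixed, $\mathrm{Err}\lesssim m+o(1)$. Since $S_{2A}w-S_Aw=Aw_t$, (24) gives $\int_0^1\|w_t\|_2^2\lesssim m+o(1)$. The same bound holds for $\partial_t(\chi v)$ on $[0,1]\times B_4$, by (21) and the energy estimate. It holds for $u_t$ on $|x|\ge4$, by the small-data theory applied to $\vartheta\vec u(0)$. Treating negative times in the same way proves (12). ∎

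## 5. Passing to a much smaller scale

**Proposition 10.** There is $\varepsilon_0>0$ with the following property. Let $u_n$ solve (3) on $|t|\le L_n$ with $\delta_n(L_n)\to0$. Suppose that $r_n=o(L_n)$ and $m_n(r_n)\le\varepsilon_0$. Then for every $R\ge1$,
$$\limsup_nm_n(Rr_n)\le C/R,\qquad G_n(Rr_n)\to0 .$$

*Proof.* Rescale so that $r_n=1$.

*Bootstrap.* We claim that $\delta_n<\varepsilon_1$ on $[1,L_n]$ for large $n$. Otherwise, along a subsequence, let $R_n\geq 1$ be the largest $R\le L_n$ with $\delta_n(R)=\varepsilon_1$. By (7), $L_n/R_n\to\infty$. Then (12) at scale $R_n$ gives $\varepsilon_1\le C_1\varepsilon_0+o(1)$, which is false for small $\varepsilon_0$. So Proposition 9 applies at every fixed scale $R\ge1$.

*Decay.* Put $\lambda=A^{-1/2}\le\frac1{10}$, $x_j=\limsup_n m_n(A^j)^{1/2}$ and $y_j=\limsup_n b_n(A^j)^{1/2}$. Then $y_j\lesssim x_j\le\varepsilon_0^{1/2}$, and (13), (14) give
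$$x_{j+1}\le\tfrac\lambda2x_j+Cy_j,\qquad y_{j+1}\le\lambda y_j+Cx_j^p .$$
For small $\varepsilon_0$, the sequence $z_j=x_j+C\lambda^{-1}y_j$ satisfies $z_{j+1}\le2\lambda z_j$. Since $p>2$, it follows that $x_j^p\lesssim(4\lambda)^j\lambda^j$. The second recursion now gives $y_j\lesssim\lambda^j$, and the first gives $x_j\lesssim\lambda^j$. By monotonicity of $m_n$ and (12),
$$\limsup_n\delta_n(R)\lesssim1/R\qquad(R\ge1).\tag{25}$$

*Virial argument.* Along a subsequence of any given subsequence, the limit
$$h(T)=\lim_n\int_{-T}^T\|\partial_tu_n\|_2^2\,dt$$
exists for all dyadic $T\ge1$. The function $h$ is nondecreasing, and bounded by (25). It suffices to show that $h=0$.

Let $K\ge8$, $R=KT$ and $\zeta=1-\vartheta(x/R)$, with $T$ large. The localized virial identity is
$$\frac d{dt}\int\zeta u_t\Lambda u=-\|u_t\|_2^2+\int\zeta F\Lambda u+O\Big(\int_{|x|\ge R}\nu[u]\Big).$$
By (25) and Lemma 5, used at scales $R$ and $8T$,
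$$\limsup_n\sup_{|t|\le2T}\int_{|x|\ge R}\nu[u_n]\lesssim\frac1R,\qquad\limsup_n\int_{|t|\le2T}\int_{|x|\le2R}|\Lambda u_n|^2\lesssim R^2 .$$
Test the identity with $1-\vartheta(|t|/T)$ and let $n\to\infty$. Since $F_n\to0$ in $L^2$, we obtain
$$h(T)\le C/K+CK\,(h(2T)-h(T))^{1/2}.$$
Letting $T\to\infty$ and then $K\to\infty$ gives $\sup h=0$. ∎

## 6. Proof of Theorem 4

We pass to subsequences freely and often omit $n$. Constants may depend on the bound for $\vec u_n(0)=(u_0,u_1)$.

**Step 1: the regularity radius.** Fix a small $\varepsilon_2>0$ and put
$$\ell(x)=\sup\Big\{r\le1:\int_{B(x,r)}\big(|u_1|^2+|\nabla u_0|^2+|u_0|^{2^*}\big)\le\varepsilon_2\Big\}.$$
This function is positive, 1-Lipschitz, and equal to $1$ near infinity.

Choose points $x^1,x^2,\dots$ successively, each minimizing $\ell$ among the $x$ for which $B(x,\ell(x))$ is disjoint from the balls already chosen. Stop when the minimum is $1$. Each chosen ball has mass $\varepsilon_2$, so the number of points is bounded. If $\ell(x)<1$, the first chosen ball that meets $B(x,\ell(x))$ satisfies
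$$\ell(x^j)\le\ell(x),\qquad|x-x^j|\le2\ell(x).\tag{26}$$
Thus $\ell^{-2}\le1+4\sum_j|x-x^j|^{-2}$, and Hardy's inequality gives $\|\varphi/\ell\|_2\lesssim\|\varphi\|_{H^1}$.

**Step 2: local estimates.** Define
$$\sigma(x)=\frac1{\ell(x)}\int_0^{\ell(x)/20}|u_t(t,x)|^2\,dt .$$
Fix $y$, and write $cB=B(y,c\,\ell(y))$. Cut off the data and force to $\frac12B$, leaving them unchanged on $\frac14B$. This shows that $u$ agrees with a small solution in the cone over $\frac14B$. In particular,
$$\int_{\frac1{10}B}\sigma\lesssim\int_{\frac12B}\Big(|u_1|^2+|\nabla u_0|^2+\frac{|u_0|^2}{\ell^2}\Big)+\int_0^1\!\!\int_{\frac12B}|F|^2.\tag{27}$$

Let $(\varphi_0,\varphi_1)\in\mathcal H$ be supported in $\frac1{20}B$, and solve $\Box\varphi=f'(u)\varphi$ in that cone with these data. By (4), the energy of $\varphi$ is controlled by that of its data. Let $\psi=\theta(t)\varphi$, where $\theta(t)=1-\vartheta(80t/\ell(y))$. Integrate the identity
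$$\frac d{dt}\int\big(u_t\psi_t+\nabla u\cdot\nabla\psi-f(u)\psi\big)=\int\big(F\psi_t+u_t(2\theta'\varphi_t+\theta''\varphi)\big).$$
With $J'(u_0)=-\Delta u_0-f(u_0)$, this gives
$$\big|\langle u_1,\varphi_1\rangle+\langle J'(u_0),\varphi_0\rangle\big|^2\lesssim\|(\varphi_0,\varphi_1)\|_{\mathcal H}^2\Big(\int_{\frac1{10}B}\sigma+\int_0^1\!\!\int_{\frac12B}|F|^2\Big).$$

Since $\ell$ is 1-Lipschitz, there is a Whitney covering by balls $\frac1{20}B_i$ such that the $\frac12B_i$ have bounded overlap. It has a subordinate partition of unity with gradients $O(1/\ell)$. Summing the last estimate and using the Hardy bound of Step 1, we get
$$\|u_1\|_2^2+\|J'(u_0)\|^2_{H^{-1}}\lesssim\int\sigma+\|F\|_{L^2}^2 .$$
It remains to show that $\int\sigma_n\to0$.

**Step 3: descent through the scales.** Clearly $\int_{\ell\ge1/2}\sigma_n\to0$. By (26), it suffices to fix $j$, translate $x^j_n$ to the origin, and show that $\int_Z\sigma_n\to0$, where
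$$Z=\{x:\ |x|\le2\ell(x),\ \ell(x)\ge\ell(0)\}.$$
By Hardy's inequality, $\int\nu[u_n](0)$ is bounded. For $0<s\le\lambda/2\le\frac12$,
$$\int_{Z\cap\{s\le\ell\le\lambda/2\}}\sigma\le\frac1s\iint_{|t|,|x|\le\lambda}|u_t|^2.\tag{28}$$

Call a sequence $\lambda_n\in(0,1]$ *good* if
$$\frac1{\lambda_n}\iint_{|t|,|x|\le\lambda_n}|\partial_tu_n|^2\to0\qquad\text{and}\qquad\int_{Z\cap\{\ell\ge\lambda_n/2\}}\sigma_n\to0 .$$
The sequence $\lambda_n=1$ is good. If a good sequence has $\ell_n(0)\gtrsim\lambda_n$, then (28) finishes the proof.

Otherwise we may assume that $\ell_n(0)=o(\lambda_n)$. Choose $L_n$ with $L_n/\lambda_n\to0$ so slowly that $\ell_n(0)=o(L_n)$ and, for every $K$,
$$\frac1{L_n}\iint_{|t|,|x|\le\lambda_n}|\partial_tu_n|^2\to0,\qquad\int_{L_n/K\le|x|\le KL_n}\nu[u_n](0)\to0.\tag{29}$$
The last condition can be met because the bounded monotone functions $s\mapsto\int_{|x|\le s\lambda_n}\nu[u_n](0)$ converge along a subsequence, and their limit has a limit as $s\downarrow0$. By (28), $\int_{Z\cap\{\ell\ge L_n\}}\sigma_n\to0$.

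Next we localize the solution. Let $\zeta_n=1-\vartheta(x/(6L_n))$. Let $U_n$ be the solution on $|t|\le L_n$ with force $F_n$ and data $\vartheta(x/L_n)\zeta_n\vec u_n(0)$. These data tend to zero by (29), and $U_n=u_n$ on $3L_n<|x|<5L_n$. Define $u_n'=u_n$ for $|x|<4L_n$ and $u_n'=U_n$ elsewhere. Then $u_n'$ solves (3) with data $\zeta_n\vec u_n(0)$. Marking its quantities by primes, (29) gives $\delta_n'(L_n)\to0$.

Set
$$r_n=\inf\{r\ge\ell_n(0):m_n'(r)\le\varepsilon_0\}.$$
Then $r_n=o(L_n)$ by (7), so Proposition 10 applies to $u_n'$. We check that $r_n$ is good.

The first condition follows from $G_n'(r_n)\to0$. By (28) and $G_n'(2Kr_n)\to0$, the integral of $\sigma_n$ over $Z\cap\{r_n/2\le\ell\le Kr_n\}$ tends to zero for every $K$.

Now let $K\ge10$, and suppose that $\frac1{10}B_i$ meets $Z\cap\{Kr_n\le\ell\le L_n\}$. Since $\ell(x)\le|x|+r_n$, the ball $\frac12B_i$ lies in $Kr_n/4\le|x|\le3L_n$, and $|x|\lesssim\ell(x)$ on it. Summing (27) gives
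$$\limsup_n\int_{Z\cap\{Kr_n\le\ell\le L_n\}}\sigma_n\lesssim\limsup_nm_n'(Kr_n/4)\lesssim1/K .$$
Hence $r_n$ is good.

If $r_n=\ell_n(0)$, we are done. Otherwise $m_n'(r_n)=\varepsilon_0$, and we repeat the construction with $\lambda_n=r_n$. The next scale $L_n^{\rm new}$ is $o(r_n)$, so
$$\int_{L_n^{\rm new}\le|x|\le L_n}\nu[u_n](0)\ge\varepsilon_0-o(1).$$
The successive annuli are disjoint and the total mass is bounded. The process therefore stops after finitely many steps. ∎

## 7. The damped equation

### Proof of Theorem 1

A solution of (1) solves (3) with $F=-u_t$. Indeed, in Inui's class $|\nabla|^{1/2}f(u)\in L^{2(d+1)/(d+3)}_{t,x}$ locally in time [I, §3]. The wave Strichartz estimates then give $u\in X$ locally in time.

A solution with negative energy blows up by [I, Theorem 1.5]. Hence $E_\infty\ge0$ and $\int_0^\infty\|u_t\|_2^2\le E_0:=E(\vec u(0))$. Write
$$P(t)=\|u(t)\|_{2^*}^{2^*},\qquad\mathcal K(t)=\langle J'(u),u\rangle=\|\nabla u\|_2^2-P=2E-\|u_t\|_2^2-\tfrac2dP.\tag{30}$$

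**Step 1: averaged bounds.** If $\|\vec u(t_0)\|_{\mathcal H}\le M$, then
$$\frac1T\int_{t_0}^{t_0+T}P\,dt\le C(M,E_0)\qquad(T\ge1).\tag{31}$$
To see this, put $h(s)=u(t_0+s)-u(t_0)$, so that $\|h(s)\|_2^2\le sE_0$. Let $\psi(s)=1-\vartheta(s/T)$. Testing (1) with $\psi h$ gives $\int_0^\infty\psi\langle J'(u),h\rangle\,ds=O(TE_0)$. On the other hand, $\|\vec u\|_{\mathcal H}^2\le2E_0+P$, and so
$$-\langle J'(u),h\rangle\ge\tfrac2dP-2E_0-CM\big(\|\nabla u\|_2+P^{p/(p+1)}\big)\ge\tfrac1dP-C(M,E_0).$$
This proves (31). Taking $t_0=0$ shows that $\liminf_{t\to\infty}\|\vec u(t)\|_{\mathcal H}<\infty$.

**Step 2: sequences with bounded norm.** Let $t_n\to\infty$ with $\vec u(t_n)$ bounded in $\mathcal H$, and put $g_n=J'(u(t_n))$. Theorem 4, applied to $u(t_n+\cdot)$, gives $u_t(t_n)\to0$ in $L^2$ and $g_n\to0$ in $H^{-1}$.

It remains to treat low frequencies. Let $\Pi_\xi$ be the Littlewood–Paley projection to a dyadic frequency $\xi\le1$. Put
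$$T=\xi^{-2},\qquad\alpha_\xi=\xi\int_0^{2T}\|u_t(t_n+s)\|_2\,ds .$$
The one-dimensional Hardy inequality gives $\sum_\xi\alpha_\xi^2\lesssim\int_{t_n}^\infty\|u_t\|_2^2\to0$.

With $u=u(t_n+s)$ and $h=u-u(t_n)$, we have $\|h\|_2\le\alpha_\xi/\xi$ for $0\le s\le2T$, and
$$g_n=-(u_{tt}+u_t)+\Delta h+\big(f(u)-f(u(t_n))\big).$$
Apply $\Pi_\xi$ and average in $s$ against a smooth bump adapted to $(T,2T)$. After integrating $u_{tt}$ by parts, the first two terms are $O(\alpha_\xi)$ in $\dot H^{-1}$.

For the last term, let $B(s)=\|u\|_{2^*}+\|u(t_n)\|_{2^*}$. If $d=4,5$, Bernstein's inequality from $L^r$, with $\frac1r=\frac12+\frac2d$, bounds it by $C\xi B^{p-1}\|h\|_2$. If $d=3$, Bernstein's inequality from $L^1$ gives the bound
$$C\xi^{1/2}B^4\|h\|_3\le C\xi^{1/2}B^{9/2}\|h\|_2^{1/2}.$$
By (31), we conclude that $\|\Pi_\xi g_n\|_{\dot H^{-1}}\lesssim\alpha_\xi$ if $d=4,5$, and $\lesssim\alpha_\xi^{1/2}$ if $d=3$. Thus
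$$g_n\to0\ \text{ in }\dot B^{-1}_{2,\infty}\ \ (d=3,4,5),\qquad g_n\to0\ \text{ in }\dot H^{-1}\ \ (d=4,5).\tag{32}$$

**Step 3: boundedness.** Apply Gérard's profile decomposition [G] to $u(t_n)$. Along a subsequence it writes $u(t_n)$ as a sum of orthogonal profiles and a remainder that is small in $L^{2^*}$. Each profile is a weak limit of rescaled translates, and both $\|\nabla\cdot\|_2^2$ and $\|\cdot\|_{2^*}^{2^*}$ decouple.

By (32), all rescaled translates of $g_n$ tend weakly to zero. So every nonzero profile is a bubble, and there are finitely many of them. We obtain (2) with a remainder $w_n$ satisfying $\|w_n\|_{2^*}\to0$, and
$$P(t_n)\to d\sum_jJ(Q_j),\qquad\mathcal K(t_n)=\|\nabla w_n\|_2^2+o(1),\qquad E_\infty=\sum_jJ(Q_j)+\tfrac12\|\nabla w_n\|_2^2+o(1).\tag{33}$$
In particular $\|\vec u(t_n)\|^2_{\mathcal H}\le dE_\infty+o(1)$.

Suppose that $\vec u$ were unbounded in $\mathcal H$. By Step 1 and continuity, there would be $t_n\to\infty$ with $\|\vec u(t_n)\|_{\mathcal H}^2$ equal to a fixed number larger than $dE_\infty$. This is a contradiction. So $\vec u$ is bounded, Steps 2 and 3 apply to every sequence, and $\|u_t(t)\|_2\to0$.

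**Step 4: the remainder vanishes.** By (33), it suffices to show that $\mathcal K(t)\to0$. For $d=4,5$ this follows from (32).

For $d=3$, $J$ is a polynomial on the separable real Hilbert space $\dot H^1$. Its Hessian is the identity minus a compact operator. Near each critical point, the analytic Lyapunov–Schmidt reduction identifies the critical values of $J$ with those of a real-analytic function of finitely many variables. Such a function has countably many critical values [SS]. By separability, so does $J$.

By (33), the limit points of $P(t)$ therefore lie in a countable set. They also form an interval, so $P(t)$ converges. By (30), $\mathcal K(t)$ converges as well. Since $u_t\in L^2_{t,x}$, we have $\|u(T)\|_2=o(\sqrt T)$, and hence
$$\int_0^T\mathcal K\,dt=\int_0^T\|u_t\|_2^2\,dt-\Big[\langle u,u_t\rangle+\tfrac12\|u\|_2^2\Big]_0^T=o(T).$$
The limit of $\mathcal K$ is therefore zero. All assertions of Theorem 1 now follow from (30) and (33). ∎

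### Proof of Corollary 2

The implication (c)⇒(d) is [I, Theorem 1.4], and (d)⇒(b) is trivial. Theorem 1 gives (b)⇒(a).

Assume (a). Then $N=0$ in Theorem 1, so $\vec u(t)\to0$ in $\mathcal H$. By Sobolev's inequality, $\mathcal K(t)\ge0$ for large $t$. Thus $y=\frac12\|u\|_2^2$ eventually satisfies $y''+y'\le\|u_t\|_2^2$, so $y$ is bounded.

Let $a=\frac{2(d+1)}{d-2}$, and split $\vec u(t_0)$ at frequency $\epsilon$. As $t_0\to\infty$, the high-frequency part tends to zero in $H^1\times L^2$. By [I, Proposition 1.1], its damped linear evolution tends to zero in $L^a_{t,x}$.

The same proposition applies to $L^a_tL^r_x$ with $r$ slightly smaller than $a$, because $\frac d2(\frac12-\frac1a)>\frac1a$. By Bernstein's inequality, the evolution of the low-frequency part is then $O(\epsilon^{d/r-d/a})$ in $L^a_{t,x}$, uniformly in $t_0$.

So the data $\vec u(t_0)$ stay bounded in $H^1\times L^2$ while their linear evolutions tend to zero in $L^a([0,\infty)\times\mathbb R^d)$. Now [I, Theorem 1.3] with $T=\infty$ gives (c). ∎

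### Proof of Corollary 3

For real radial sequences, the centres in (2) can be taken to be zero and the profiles real and radial. Such bubbles are rescalings of $\pm W$. Hence $N=E_\infty/J(W)$ does not depend on the sequence. For $\iota\in\{\pm1\}^N$ let
$$\mathrm d_\iota(t)=\inf_{\lambda_1,\dots,\lambda_N>0}\Big(\Big\|u(t)-\sum_j\iota_j\lambda_j^{-\kappa}W(\cdot/\lambda_j)\Big\|_{\dot H^1}+\sum_{j<N}\frac{\lambda_j}{\lambda_{j+1}}\Big).$$
These functions are continuous, and $\min_\iota\mathrm d_\iota(t)\to0$ by Theorem 1. Two different $\mathrm d_\iota$ cannot tend to zero along the same sequence, because weak limits of rescalings determine the ordered signs. By connectedness, a single $\mathrm d_\iota$ tends to zero as $t\to\infty$. ∎
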